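\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\nb}{\nabla_b}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}
\title{The Neumann problem on smooth domains in CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{subelliptic PDE; Neumann problem; characteristic points; layer potentials}
\subjclass[2020]{Primary 58J32; Secondary 35R03, 35H20}

\begin{abstract}
We solve the Neumann problem for the CR Yamabe operator by a single layer potential on every smooth domain in $\mathbb{S}^{2n+1}$, or in any closed pseudohermitian manifold of positive Tanaka--Webster scalar curvature. Characteristic points are allowed, and the data may lie in $L^p$ for $1<p<\max\{3,n+1\}+\eps$. We also show that this range is sharp in every dimension.
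\end{abstract}
\maketitle

\section{Introduction}

Let $(M^{2n+1},T^{1,0},\theta)$ be a closed, connected, strictly pseudoconvex pseudohermitian manifold, with volume form $dv=\theta\wedge(d\theta)^n$ and Carnot--Carath\'eodory distance $d$. Let
\[
L=\Delta_b+V,\qquad \Delta_b=\nb^*\nb,
\]
where $V$ is smooth and positive. The main example is the CR Yamabe operator of a contact form with positive Tanaka--Webster scalar curvature, such as the standard one on $\mathbb{S}^{2n+1}$.

Let $\Omega=\{\rho>0\}$ be a domain with boundary $\Sigma=\{\rho=0\}\neq\emptyset$, where $\rho\in C^\infty(M)$ and $d\rho\ne0$ on $\Sigma$. The \emph{characteristic set} is $\mc C=\{\zeta\in\Sigma:\nb\rho(\zeta)=0\}$. On $\Sigma\setminus\mc C$, the field $\nu=\nb\rho/|\nb\rho|$ is the inward horizontal normal. We give $\Sigma$ the measure $d\sigma=|\iota_\nu dv|$, for which $\mc C$ is a null set, and study the Neumann problem
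\begin{equation}\label{N}
\begin{cases}
Lu=0&\text{in }\Omega,\\
\nabla_\nu u=h&\text{on }\Sigma.
\end{cases}
\end{equation}
To interpret the boundary condition, put $\Omega_\pm=\{\pm\rho>0\}$ and
\[
\Gamma_\pm(\zeta)=\{\xi\in\Omega_\pm: d(\xi,\zeta)<2d(\xi,\Sigma)\},\qquad \zeta\in\Sigma.
\]
Limits within these regions are called nontangential. We write $F^*(\zeta)$ for the supremum of $|F|$ over those of the regions $\Gamma_\pm(\zeta)$ on which $F$ is defined. A \emph{solution} of \eqref{N} is a function $u\in C^\infty(\Omega)$ such that $Lu=0$, $(\nb u)^*\in L^1(\Sigma)$, and $\langle\nb u,\nu\rangle\to h$ nontangentially almost everywhere.

Let $G$ be the Green's function of $L$ on $M$, and let
\[
\mc Sf(\xi)=\oint_\Sigma G(\xi,\eta)f(\eta)\,d\sigma(\eta)
\]
be the single layer potential. We will see that if $f\in L^p(\Sigma)$ and $1<p<\infty$, then $\langle\nb\mc Sf,\nu\rangle$ has nontangential limits $\nabla_\nu^\pm\mc Sf$ from $\Omega_\pm$. They satisfy
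\begin{equation}\label{jump}
\nabla_\nu^\pm\mc Sf=(\mp\tfrac12I+\mc N)f,
\end{equation}
where the operator $\mc N:=\frac12(\nabla_\nu^++\nabla_\nu^-)\mc S$ is bounded on $L^p(\Sigma)$. Set
\[
p_n:=\max\{3,n+1\}.
\]

\begin{Thm}\label{thm:main}
There is an $\eps>0$, depending on $L$ and $\Omega$, such that the following holds for $1<p<p_n+\eps$. The operator $-\frac12I+\mc N$ is invertible on $L^p(\Sigma)$. For each $h\in L^p(\Sigma)$, problem \eqref{N} has exactly one solution, namely
\[
u=\mc Sf,\qquad f=(-\tfrac12I+\mc N)^{-1}h,
\]
and $\|(\nb u)^*\|_{L^p(\Sigma)}\le C\|h\|_{L^p(\Sigma)}$. If $p\ge2$, then $u$ lies in the Folland--Stein space $S^{1,2}(\Omega)$ and solves \eqref{N} weakly.
\end{Thm}

No assumption is made on the characteristic set. When it is empty, more is true.

\begin{Thm}\label{thm:nonchar}
If $\mc C=\emptyset$, then the conclusions of Theorem~\ref{thm:main} hold for all $1<p<\infty$. If moreover $h\in C^\infty(\Sigma)$, then $f\in C^\infty(\Sigma)$ and $u\in C^\infty(\overline\Omega)$.
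\end{Thm}

The closest earlier results concern $L^2$ data on special domains without characteristic points. Case, Chen, Wang, Yang and Yung \cite[Theorems 1.1 and 1.2]{CCWYY} treated smooth and $L^2$ data on the domain in $\mathbb S^3$ bounded by the Clifford torus. There $\mc N$ is a principal value convolution operator \cite[Proposition 3.1]{CCWYY}, and they proved $\|\mc N\|_{L^2\to L^2}<\frac12$ by computer-assisted estimates of its Fourier coefficients. Before that, Orponen and Villa \cite{OV} had solved the $L^2$ problem on flag domains in the Heisenberg group $\He^1$ by means of Rellich identities. They raised the questions of other exponents and other domains.

In the presence of characteristic points, variational solutions were constructed by Nhieu \cite{Nh}, and continuous data on the Kor\'anyi ball were considered in \cite{DKM}. The $L^p$ Dirichlet problem has been solved under an outer ball condition \cite{CGN}. For layer potentials on H\"older spaces away from $\mc C$, see \cite{Je81,CGS}. Some regularity of $\Sigma$ is needed for estimates of $\nb\mc S$, since the Heisenberg Riesz transform is unbounded on certain intrinsic Lipschitz graphs \cite{CLY}.

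Jerison \cite{Je81} showed that a smooth boundary behaves like a cone at a characteristic point. Accordingly, Theorem~\ref{thm:main} resembles the theorem of Dahlberg and Kenig \cite{DK} for Euclidean Lipschitz domains, where the sharp range is $1<p<2+\eps$. Our range is sharp in the same sense.

\begin{Thm}\label{thm:sharp}
Let $n\ge1$ and $p>p_n$, and let $L$ be the CR Yamabe operator of $\mathbb S^{2n+1}$. There are a smooth domain $\Omega\subset\mathbb S^{2n+1}$ and an $h\in L^\infty(\Sigma)$ for which the solution of \eqref{N} has $(\nb u)^*\notin L^p(\Sigma)$. In particular, $-\frac12I+\mc N$ is not surjective on $L^p(\Sigma)$.
\end{Thm}

The operator $\mc N$ is in general not compact, and we do not try to estimate its norm. Instead we build the inverse of $-\frac12I+\mc N$ from the Neumann function, in the spirit of Kenig and Pipher \cite{KP}. At scales below $|\nb\rho|$ the boundary is uniformly noncharacteristic, and Christ's local $T(b)$ theorem \cite{Ch} applies. At larger scales solutions are only H\"older continuous, so their gradients may be as large as $|\nb\rho|^{-\beta}$ for some $\beta<1$. On the other hand, $\sigma(\{|\nb\rho|<s\})=O(s^{n+1})$, and this accounts for the exponent $n+1$. When $n=1$, we pass from $2$ to $3$ by a Liouville theorem at degenerate characteristic points.

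Section~\ref{s2} describes the geometry of $\Sigma$ and lists the known estimates that we use. Solutions with zero Neumann data are studied in Section~\ref{s3}, and layer potentials in Section~\ref{s4}. Section~\ref{s5} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:nonchar}, and Section~\ref{s6} that of Theorem~\ref{thm:sharp}.

\section{Setup and notations}\label{s2}

\subsection{Pseudohermitian geometry}
Put $Q=2n+2$ and $\delta(\xi)=d(\xi,\Sigma)$. Metric balls are denoted $B(\xi,r)$, and $\Sigma(\zeta,r)=\Sigma\cap B(\zeta,r)$. Implicit constants may depend on $L$, $\rho$ and $p$, and all radii are bounded by a fixed constant.

We realize $\He^n$ as $\R^n\times\R^n\times\R$ with the product
\[
(x,y,t)(x',y',t')=(x+x',y+y',t+t'+x\cdot y').
\]
It carries the dilations $D_r(x,y,t)=(rx,ry,r^2t)$, the gauge $\|(x,y,t)\|=((|x|^2+|y|^2)^2+t^2)^{1/4}$, and the left-invariant fields
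\[
X_j=\partial_{x_j},\qquad X_{n+j}=\partial_{y_j}+x_j\partial_t\qquad(1\le j\le n).
\]
Let $\Delta_0=-\sum X_j^2$. By Darboux's theorem, each point of $M$ is the origin of a chart in which $\theta=dt-x\cdot dy$. In such a chart $d(\xi,\eta)\approx\|\xi^{-1}\eta\|$ and
\[
L=-\sum X_ia_{ij}X_j+V
\]
with $(a_{ij})$ smooth and positive definite. Linear symplectic maps lift to automorphisms of $\He^n$, so we may take $(a_{ij})(0)$ to be a multiple of the identity. We are then still free to rotate.

To \emph{rescale at $(\xi,r)$} is to pull back by $\eta\mapsto\xi\cdot D_r\eta$. The rescaled operators $r^2L$ have coefficients bounded in $C^\infty$ on bounded sets, uniformly in $\xi$ and small $r$.

\subsection{The boundary}
It is known \cite{DGN} (see also \cite[Section 1]{CGN}) that
\begin{equation}\label{ahl}
\sigma(\Sigma(\zeta,r))\approx r^{Q-1},\qquad\zeta\in\Sigma.
\end{equation}
So $\Sigma$ is a space of homogeneous type. We denote its Hardy--Littlewood maximal operator by $\mc M$. The basic length scale in this paper is
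\[
\ell:=(|\nb\rho|^4+\rho^2)^{1/4},
\]
which vanishes exactly on $\mc C$.

In a chart centered at $\zeta_0\in\mc C$, the boundary is a graph $t=\varphi(z)$, where $z=(x,y)$. On it
\[
\ell\approx|E(z)|,\qquad d\sigma\approx|E(z)|\,dz,\qquad\text{where }E:=(-\partial_x\varphi,\ x-\partial_y\varphi).
\]
If $n=1$, we call $\zeta_0$ \emph{degenerate} when the matrix $DE(0)$ is singular.

\begin{Lem}\label{lem:geom}
\begin{enumerate}[(a)]
\item The function $\ell$ is Lipschitz with respect to $d$, and $\delta\approx|\rho|/\ell\le\ell$. In particular, $\ell(\xi)\gtrsim\ell(\zeta)$ for $\xi\in\Gamma_\pm(\zeta)$.
\item For $\zeta\in\Sigma$ and $0<s\le r$,
\begin{equation}\label{sub}
\sigma\big(O\cap\{\ell\le s\}\cap\Sigma(\zeta,r)\big)\lesssim(s/r)^\kappa r^{Q-1}
\end{equation}
with $O=\Sigma$ and $\kappa=n+1$. If $n=1$ and $\zeta_0\in\Sigma$ is not a degenerate characteristic point, then \eqref{sub} holds with $\kappa=3$ for some neighborhood $O$ of $\zeta_0$.
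\end{enumerate}
\end{Lem}

\begin{proof}
(a) Since $|\nb(\ell^4)|\lesssim\ell^3$, the function $\ell$ is Lipschitz. Hence $|\rho|\lesssim\delta(\ell+\delta)$, which together with $|\rho|\le\ell^2$ gives $|\rho|/\ell\lesssim\delta$. Conversely, if $|\nb\rho|^2\ge C|\rho|$ with $C$ large, then the integral curve of $\nu$ reaches $\Sigma$ within length $2|\rho|/|\nb\rho|$. Otherwise $\ell\approx|\rho|^{1/2}$, and $\delta\lesssim|\rho|^{1/2}$ because the Euclidean distance to $\Sigma$ is $O(|\rho|)$. Finally, $\ell(\zeta)\le\ell(\xi)+C\delta(\xi)\lesssim\ell(\xi)$ for $\xi\in\Gamma_\pm(\zeta)$.

(b) Near a noncharacteristic point $\ell$ is bounded below, so there is nothing to prove. Let $\zeta_0\in\mc C$, and let $k$ be the rank of $DE(0)$. The matrix $DE-(DE)^T$ is the standard symplectic matrix up to sign, so $k\ge n$. Suitable $k$ components of $E$ and $2n-k$ components of $z$ form a coordinate system near $0$. There, the set $\{|E|\lesssim s\}$ meets a Euclidean ball of radius $Cr$ in Lebesgue measure $O(s^kr^{2n-k})$. Multiplying by the density $|E|\lesssim s$ gives \eqref{sub} near $\zeta_0$, with $\kappa=k+1$. Compactness finishes the proof.
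\end{proof}

By \eqref{ahl}, the set of $\zeta$ with $\xi\in\Gamma_\pm(\zeta)$ has measure comparable to $\delta(\xi)^{Q-1}$. Fubini's theorem therefore gives
\begin{equation}\label{fub}
\int_A|F|\,dv\lesssim\eps\oint_\Sigma(F1_A)^*\,d\sigma\qquad\text{if $\delta\approx\eps$ on $A$}.
\end{equation}
Summing over dyadic $\eps$, we get for $\zeta\in\Sigma$ and $0\le\beta<1$
\begin{equation}\label{car}
\int_{\Omega_\pm\cap B(\zeta,r)}|F|\,\delta^{-\beta}dv\lesssim r^{1-\beta}\oint_{\Sigma(\zeta,Cr)}F^*\,d\sigma.
\end{equation}

\begin{Lem}\label{lem:div}
Let $W$ be a locally Lipschitz horizontal vector field on $\Omega_\pm$, with $\Div W\in L^1(\Omega_\pm)$ and $W^*\in L^1(\Sigma)$. If $\langle W,\nu\rangle\to q$ nontangentially almost everywhere, then $\int_{\Omega_\pm}\Div W\,dv=\mp\oint_\Sigma q\,d\sigma$.
\end{Lem}

\begin{proof}
The function $\tilde\delta=|\rho|/\ell$ is smooth on $\Omega_\pm$ and comparable to $\delta$. The field $\nb(\rho/\ell)$ is bounded and equals $\nu$ on $\Sigma\setminus\mc C$. So $w=\langle W,\nb(\rho/\ell)\rangle$ has $w^*\in L^1$ and nontangential limit $q$. Let $\chi$ be smooth, zero on $[0,1]$ and one on $[2,\infty)$. Then
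\[
\int_{\Omega_\pm}\chi(\tilde\delta/\eps)\Div W\,dv=\mp\int_{\Omega_\pm}\eps^{-1}\chi'(\tilde\delta/\eps)\,w\,dv.
\]
Replace $w$ in the last integral by a function $\tilde q\in C(M)$ that vanishes near $\mc C$. By the coarea formula, the integral then tends to $\oint\tilde q\,d\sigma$ as $\eps\to0$. By \eqref{fub} and dominated convergence, the error made has upper limit $O(\|q-\tilde q\|_{L^1(\Sigma)})$, which can be made arbitrarily small.
\end{proof}

\subsection{Weak solutions}
We say that $u$ solves $\Delta_bu=F$ in $\Omega\cap B$ \emph{with zero Neumann data} if $u,\nb u\in L^2(\Omega\cap K)$ for compact $K\subset B$, and
\[
\int_\Omega\langle\nb u,\nb\phi\rangle\,dv=\int_\Omega F\phi\,dv\qquad\text{for all }\phi\in C_c^\infty(B).
\]
We now list the known results that we need.

Monti and Morbidelli \cite{MM} proved that bounded $C^{1,1}$ domains in $\He^n$ are non-tangentially accessible, and hence uniform. This applies in charts to $\Omega_\pm$. Consequently $C^\infty(\overline\Omega_\pm)$ is dense in $S^{1,2}(\Omega_\pm)$ \cite{GN}. Moreover, for $\xi\in\overline\Omega_\pm$ and small $r$, the set $\Omega_\pm\cap B(\xi,r)$ has volume comparable to $r^Q$, and \cite{Je86,BS}
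\begin{equation}\label{poi}
\inf_{c\in\R}\int_{\Omega_\pm\cap B(\xi,r)}|u-c|\,dv\lesssim r\int_{\Omega_\pm\cap B(\xi,Cr)}|\nb u|\,dv.
\end{equation}
So the De Giorgi--Nash--Moser theory holds up to the boundary; see \cite{Stu} and \cite[Chapter 3]{GSC}. Solutions of $\Delta_bu=F\in L^\infty$ with zero Neumann data are continuous up to $\Sigma$, and there is an $\alpha\in(0,1)$ such that, for $s\le r$,
\begin{equation}\label{HN}
\osc_{\Omega\cap B(\xi,s)}u\lesssim(s/r)^\alpha\Big(\osc_{\Omega\cap B(\xi,r)}u+r^2\|F\|_\infty\Big).
\end{equation}
Since $\Omega$ has positive density at $\Sigma$, every point of $\Sigma$ is regular for the Dirichlet problem in $\Omega_-$. Solutions of $\Delta_bu=F$ in $\Omega_-$ that are continuous up to $\Sigma$ satisfy \cite{Da}
\begin{equation}\label{HD}
\osc_{\Omega_-\cap B(\xi,s)}u\lesssim(s/r)^\alpha\Big(\osc_{\Omega_-\cap B(\xi,r)}u+r^2\|F\|_\infty\Big)+\osc_{\Sigma\cap B(\xi,r)}u.
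\end{equation}
If such a solution vanishes on $\Sigma\cap B$, then locally it lies in $S^{1,2}$ with zero trace. This follows from Caccioppoli's inequality for $(|u|-\eps)_+$.

The Green's function satisfies $G\approx d^{2-Q}$, and $k$ horizontal derivatives of it are $O(d^{2-Q-k})$ \cite{SC}. Finally, the Neumann heat kernel of $\Omega$ has Gaussian bounds \cite{GSC}. Since $V>0$, integration in time gives the \emph{Neumann function} $N$. It is symmetric, continuous off the diagonal of $\overline\Omega\times\overline\Omega$, and
\[
0\le N(\xi,\eta)\lesssim d(\xi,\eta)^{2-Q}.
\]
For bounded $F$, the function $\int_\Omega N(\cdot,\eta)F(\eta)\,dv$ solves $Lu=F$ with zero Neumann data. Away from $\eta$, the function $N(\cdot,\eta)$ solves $Lu=0$ with zero Neumann data.

\section{Solutions with zero Neumann data}\label{s3}

Call $U$ \emph{admissible} in a ball $B$ if it is bounded and continuous on $B$, $LU=0$ in $B\setminus\Sigma$, and $U|_\Omega$ has zero Neumann data. Thus $U|_{\Omega_-}$ solves a Dirichlet problem whose data come from $U|_\Omega$. Apply \eqref{HD} between the radii $s$ and $\sqrt{sr}$, and \eqref{HN} to its last term. With $\alpha_0=\alpha/2$, this gives
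\begin{equation}\label{HU}
\osc_{B(\xi,s)}U\lesssim(s/r)^{\alpha_0}\Big(\osc_{B(\xi,r)}U+r^2\sup_{B(\xi,r)}|VU|\Big).
\end{equation}
The results of this section are local and allow $V=0$, so they also apply to $\Delta_0$ on $\He^n$. The estimates at points of $\Omega$ use only $U|_\Omega$.

\begin{prop}\label{prop:grad}
Let $\beta_0=1-\alpha_0$. If $\xi\notin\Sigma$ and $U$ is admissible in $B(\xi,r)$, then
\begin{equation}\label{grad}
|\nb U(\xi)|\lesssim\frac1r\Big(1+\frac r{\ell(\xi)}\Big)^{\beta}\sup_{B(\xi,r)}|U|
\end{equation}
with $\beta=\beta_0$. If $n=1$ and $\zeta_0\in\mc C$ is degenerate, then \eqref{grad} holds with $\beta=\frac35$ for $\xi$ near $\zeta_0$.
\end{prop}

We need two lemmas, whose proofs are given at the end of the section. The first is a scale-invariant form of the regularity theorem of Kohn and Nirenberg \cite{KN}.

\begin{Lem}\label{lem:KN}
There is a $c>0$ with the following property. Let $\xi\in\overline\Omega_\pm$ and $0<r\le c\ell(\xi)$. Let $Lu=F$ weakly in $\Omega_\pm\cap B(\xi,r)$, with $F$ smooth up to $\Sigma$, and with either zero Neumann data or smooth Dirichlet data $g$. Then $u$ is smooth up to $\Sigma$. After rescaling at $(\xi,r)$, each $C^k$ norm of $u$ on the half-size ball is controlled by the $L^2$ norm of $u$ and finitely many derivatives of $r^2F$ and $g$. The constants do not depend on $\xi$ or $r$.
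\end{Lem}

\begin{Lem}\label{lem:liou}
Let $D\subset\He^1$ be one of the domains $\{\pm(t-\lambda x^2)>0\}$, where $\lambda\in\R$. Let $W$ be admissible for $\Delta_0$ and $D$ in every ball. If $|W(\xi)|\lesssim(1+\|\xi\|)^\gamma$ for some $\gamma<\frac12$, then $W$ is constant.
\end{Lem}

Let $U$ be admissible in $B(\xi,r)$, with $r\le c\ell(\xi)$. Apply Lemma~\ref{lem:KN} to $U-U(\xi)$, first in $\Omega$ and then in $\Omega_-$. For $\xi,\xi'\in\overline\Omega_\pm$ with $d(\xi,\xi')\le r/4$, and with derivatives taken from $\Omega_\pm$, we obtain
\begin{equation}\label{C2}
|\nb U(\xi)|\lesssim r^{-1}\osc_{B(\xi,r)}U+r\sup_{B(\xi,r)}|U|,\qquad
|X_jU(\xi)-X_jU(\xi')|\lesssim\frac{d(\xi,\xi')}{r^2}\sup_{B(\xi,r)}|U|.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:grad}]
The first claim follows from \eqref{C2} at the radius $s=\min\{r,c\ell(\xi)\}$, together with \eqref{HU}.

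For the second, we show that for some $C$,
\begin{equation}\label{better}
\osc_{B(\zeta,s)}U\le C(s/r)^{2/5}\sup_{B(\zeta,r)}|U|
\end{equation}
whenever $\zeta\in\Sigma(\zeta_0,1/C)$, $C\ell(\zeta)\le s\le r\le1/C$, and $U$ is admissible in $B(\zeta,r)$. This suffices. Indeed, if $\zeta$ is a boundary point nearest to $\xi$, then $d(\xi,\zeta)+\ell(\zeta)\lesssim\ell(\xi)$. So when $r\gg\ell(\xi)$ we may use \eqref{better}, with $s$ a large multiple of $\ell(\xi)$, in place of \eqref{HU}.

We prove \eqref{better} by a blow-up argument as in \cite{Si}. Suppose it fails for $C=k$, with data $\zeta_k,s_k',r_k,U_k$ and $\sup|U_k|=1$. Put
\[
\Theta_k(s)=(r_k/s)^{2/5}\osc_{B(\zeta_k,s)}U_k,
\]
and choose $s_k\in[s_k',r_k]$ where $\Theta_k$ is at least half its supremum over this interval. Then $\Theta_k(s_k)\ge k/2$, so $r_k/s_k\to\infty$.

Let $m_k=\osc_{B(\zeta_k,s_k)}U_k$, and let $W_k$ be the rescaling of $(U_k-U_k(\zeta_k))/m_k$ at $(\zeta_k,s_k)$. It has oscillation $1$ on the rescaled unit ball, and at most $2R^{2/5}$ on the ball of radius $R\in[1,r_k/s_k]$. The term $VU_k$ contributes a right-hand side of size $O(s_k^2/m_k)\to0$. By \eqref{HU}, a subsequence of $W_k$ converges locally uniformly to a nonconstant function $W$ with $|W(\xi)|\lesssim(1+\|\xi\|)^{2/5}$.

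Rotate the chart at $\zeta_0$ so that $\partial_yE(0)=0$. Then $\varphi=\lambda x^2+O(|z|^3)$ for some $\lambda$. If $\zeta_k=(z_k,\varphi(z_k))$, then the rescaling of $s_k^{-2}(t-\varphi)$ is
\[
t+s_k^{-1}E(z_k)\cdot z-\tfrac12D^2\varphi(z_k)(z,z)+O(s_k).
\]
Since $\ell(\zeta_k)\le s_k/k$, this converges smoothly to $t-\lambda x^2$. So the rescaled domains $\Omega_k$ converge to a domain $D$ as in Lemma~\ref{lem:liou}, and the rescaled operators converge to a multiple of $\Delta_0$. By Caccioppoli's inequality, $1_{\Omega_k}\nb W_k$ is bounded in $L^2_{\mathrm{loc}}$, and it converges weakly to $1_D\nb W$. Hence $W$ is admissible for $\Delta_0$ and $D$, contradicting Lemma~\ref{lem:liou}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:KN}]
We follow the commutator method of \cite{KN}. We treat a neighborhood of a boundary point; in the interior the same argument applies with all variables tangential. Subtracting an extension of $g$, we may assume that $g=0$.

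Rescale at $(\xi,r)$. If $c$ is small and the ball meets $\Sigma$, then $z_0=\pm\rho/(r\ell(\xi))$ is bounded in $C^\infty$ and $|\nb z_0|\approx1$. Complete $z_0$ to a coordinate system $(z_0,z')$, with $z'$ constant along the integral curves of $\nu$. Then $Z_0=\partial/\partial z_0$ is horizontal. Complete it to an orthogonal horizontal frame by fields $Z_1,\dots,Z_{2n-1}$, which are tangent to the level sets of $z_0$. The form of the operator becomes
\[
\mc E(u,w)=\int_{z_0>0}\Big(\sum b_j\,Z_ju\,Z_jw+b\,uw\Big)dz,
\]
where $b_j\gtrsim1$ and all coefficients are uniformly bounded in $C^\infty$.

Let $\|\cdot\|_s$ be the norm of $\mc H^s=L^2(\R_+;H^s(\R^{2n}))$, and put $[w]=\|w\|_0+\sum\|Z_jw\|_0$. For $w$ supported in the chart,
\begin{equation}\label{subell}
\|w\|_{1/4}\lesssim[w].
\end{equation}
Indeed, \eqref{poi} implies $|w(z)-w(\tilde z)|\lesssim d(z,\tilde z)(m(z)+m(\tilde z))$ off a null set, where $m$ is the maximal function of $|\nb w|$ on the half-space \cite[Section 3]{HK}. Since $d(z,\tilde z)\lesssim|z-\tilde z|^{1/2}$, a tangential translation by $h$ changes $w$ by $O(|h|^{1/2}[w])$ in $L^2$. This gives \eqref{subell}.

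Suppose that $u$ and all $Z_ju$ are locally in $\mc H^{s-1/4}$. For $s=\frac14$ this is Caccioppoli's inequality. By \eqref{subell}, $u$ is then locally in $\mc H^s$. Let $A=\psi'\langle D_{z'}\rangle^s\chi(\eps D_{z'})\psi$, where $\psi,\psi',\chi$ are cutoff functions. Uniformly in $\eps$, the operators $A$, $[Z_j,A]$ and $[A^*,Z_j]$ are tangential of order $s$, and $[b_j,A]$ has order $s-1$. Both $A$ and $A^*$ preserve the domain of $\mc E$. Up to terms involving $b$,
\[
\mc E(Au,Au)-\mc E(u,A^*Au)=\sum_j\Big\{\big(b_j[Z_j,A]u+[b_j,A]Z_ju,\,Z_jAu\big)+\big(b_jZ_ju,\,[A^*,Z_j]Au\big)\Big\}.
\]
The last pairing is at most $C\|Z_ju\|_{s-1/4}\|Au\|_{1/4}$, where norms of $u$ are local. Using \eqref{subell} and the equation, we get
\[
[Au]\lesssim\|u\|_s+\sum\|Z_ju\|_{s-1/4}+\|r^2F\|_s.
\]
Letting $\eps\to0$ shows that each $Z_ju$ is locally in $\mc H^s$. By induction, all tangential derivatives of $u$ and $Z_0u$ are bounded in $L^2$. The equation expresses $Z_0^2u$ in terms of these, and differentiating it bounds the remaining derivatives.
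\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:liou}]
Since $D$ is dilation invariant, \eqref{HU} holds at all scales. The left translation $(x,y,t)\mapsto(x,y+h,t)$ preserves $D$. For large $R$, it moves the points of $B(0,R)$ by $O_h(R^{1/2})$. So if an admissible function is $O(R^{\gamma'})$ on $B(0,R)$, then its difference under this translation is admissible and $O(R^{\gamma'-\alpha_0/2})$. Some iterated difference of $W$ therefore vanishes. Thus $j\mapsto W(x,y+jh,t)$ is a polynomial of sublinear growth, and so $W$ does not depend on $y$.

Put $s=x|x|/2$. Then
\[
(W_x^2+x^2W_t^2)\,dx\,dt=\sqrt2\,|s|^{1/2}(W_s^2+W_t^2)\,ds\,dt.
\]
Both $D$ and its exterior become sectors symmetric about the $t$-axis. In polar coordinates $(\varrho,\vartheta)$, with $\vartheta$ measured from the axis of the sector, each has the form $\{|\vartheta|<\vartheta_0\}$ with $0<\vartheta_0<\pi$. Let $w=|\sin\vartheta|^{1/2}$, and consider
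\[
-(wf')'=\mu wf\qquad\text{on }(-\vartheta_0,\vartheta_0).
\]
This Sturm--Liouville problem is regular, because $w$ and $1/w$ are integrable.

We claim that all Dirichlet eigenvalues and all nonzero Neumann eigenvalues are at least $\frac3{16}$. The functions $f_1=\cos^{1/2}(\vartheta/2)$ on $(-\pi,\pi)$ and $f_2=\sin^{1/2}(\vartheta/2)$ on $(0,\pi)$ are positive solutions with $\mu=\frac3{16}$. If $f>0$ is the first Dirichlet eigenfunction, then
\[
(\mu-\tfrac3{16})\int_{-\vartheta_0}^{\vartheta_0}wff_1\,d\vartheta=-\big[wf'f_1\big]_{-\vartheta_0}^{\vartheta_0}\ge0.
\]
The first nonconstant Neumann eigenfunction $f$ has exactly one zero. By symmetry it is odd, and we may take it positive on $(0,\vartheta_0]$. Then
\[
(\mu-\tfrac3{16})\int_0^{\vartheta_0}wff_2\,d\vartheta=(wff_2')(\vartheta_0)\ge0.
\]
This proves the claim.

Now let $f$ be a Neumann eigenfunction for $D$, and put $a(\varrho)=\int Wfw\,d\vartheta$. Testing the equation with $\psi(\varrho)f(\vartheta)$ gives $(\varrho^{3/2}a')'=\mu\varrho^{-1/2}a$. Since $a$ is bounded near $0$, it is a multiple of $\varrho^k$, where $k\ge0$ and $k(k+\frac12)=\mu$. If $\mu\ne0$, then $k\ge\frac14$. But $a=O(\varrho^{\gamma/2})$ at infinity, so $a=0$. Hence $W$ is constant on $D$. Subtract this constant, and repeat the argument in the exterior sector with the Dirichlet eigenfunctions.
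\end{proof}

\section{The single layer potential}\label{s4}

We estimate $\mc S$ together with a second potential, which will produce the inverse of $-\frac12I+\mc N$. Let $\omega^\xi$ be the $L$-harmonic measure of $\Omega_-$. For $\eta\in\overline\Omega$, put
\[
\Pi(\xi,\eta)=\begin{cases}N(\xi,\eta),&\xi\in\overline\Omega,\\ \oint_\Sigma N(\zeta,\eta)\,d\omega^\xi(\zeta),&\xi\in\Omega_-,\end{cases}
\qquad\text{and}\qquad
\mc Uh(\xi)=\oint_\Sigma\Pi(\xi,\eta)h(\eta)\,d\sigma(\eta).
\]

\begin{prop}\label{prop:max}
There is a $p_*>p_n$, with $p_*=\infty$ if $\mc C=\emptyset$, such that
\[
\|(\nb\mc Sh)^*\|_{L^p}\lesssim\|h\|_{L^p}\quad(1<p<\infty),\qquad
\|(\nb\mc Uh)^*\|_{L^p}\lesssim\|h\|_{L^p}\quad(1<p<p_*).
\]
In these ranges, $\nb\mc Sh$ and $\nb\mc Uh$ have nontangential limits almost everywhere from both sides, and
\begin{equation}\label{jumps}
(\nabla_\nu^+-\nabla_\nu^-)\mc Sh=-h,\qquad\nabla_\nu^+\mc Uh=-h.
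\end{equation}
\end{prop}

In particular, \eqref{jump} holds. For the rest of this section, $(P,\mc P)$ denotes either $(G,\mc S)$ or $(\Pi,\mc U)$. Derivatives of $P$ act on the first variable, and on $\Sigma\setminus\mc C$ they are taken from a fixed side.

\subsection{Kernel estimates}

\begin{Lem}\label{lem:ker}
The function $\Pi(\cdot,\eta)$ is admissible away from $\eta$. With $r=d(\xi,\eta)$,
\begin{equation}\label{size}
|P(\xi,\eta)|\lesssim r^{2-Q},\qquad|\nb P(\xi,\eta)|\lesssim r^{1-Q}\Big(1+\frac r{\ell(\xi)}\Big)^\beta.
\end{equation}
Here $\beta=0$ for $P=G$, and $\beta$ is as in Proposition~\ref{prop:grad} for $P=\Pi$. Suppose moreover that $r\lesssim\ell(\xi)$, that $\xi,\xi'\in\overline\Omega_\pm$ and $\eta,\eta'\in\Sigma$, and that $s=d(\xi,\xi')+d(\eta,\eta')$ is at most a small multiple of $r$. Then
\begin{equation}\label{smooth}
|X_jP(\xi,\eta)-X_jP(\xi',\eta')|\lesssim(s/r)^{\alpha_0}r^{1-Q}.
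\end{equation}
\end{Lem}

\begin{proof}
Only $\Pi$ needs discussion. Cut $N(\cdot,\eta)$ off near $\eta$, and solve the Dirichlet problem in $\Omega_-$ with these data. By the maximum principle, the solutions are $O(G(\cdot,\eta))$. As the cutoff is removed they increase to $\Pi(\cdot,\eta)$, and by \eqref{HD} the limit is continuous away from $\eta$. This gives admissibility and the first bound in \eqref{size}. The second follows from Proposition~\ref{prop:grad}.

By \eqref{C2}, the estimate \eqref{smooth} reduces to showing that, for all $\xi\in M$,
\begin{equation}\label{hold}
|\Pi(\xi,\eta)-\Pi(\xi,\eta')|\lesssim(s/r)^{\alpha/2}r^{2-Q}.
\end{equation}
For $\xi\in\overline\Omega$ this holds with exponent $\alpha$, by \eqref{HN} and the symmetry of $N$.

Let $\xi\in\Omega_-$, and let $G_-\le G$ be the Dirichlet Green's function of $\Omega_-$. For $\lambda\le r/10$, take $\psi\ge0$ equal to one on $B(\eta,\lambda)$ and supported in $B(\eta,2\lambda)$, with $|L\psi|\lesssim\lambda^{-2}$. By \eqref{HD}, $G_-(\xi,\cdot)\lesssim(\lambda/r)^\alpha r^{2-Q}$ on the support of $\psi$. Hence
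\[
\omega^\xi(\Sigma(\eta,\lambda))\le\oint\psi\,d\omega^\xi=-\int_{\Omega_-}G_-(\xi,\cdot)L\psi\,dv\lesssim(\lambda/r)^{Q-2+\alpha}.
\]
The same bound holds at $\eta'$, and the total mass of $\omega^\xi$ is at most one.

Now integrate $|N(\zeta,\eta)-N(\zeta,\eta')|$ against $\omega^\xi$. Where $d(\zeta,\eta)\le Cs$, we bound the two terms separately and get $O((s/r)^\alpha r^{2-Q})$. On a dyadic shell $d(\zeta,\eta)\approx\lambda\ge Cs$, the integrand is $O((s/\lambda)^\alpha\lambda^{2-Q})$. These shells contribute $O((s/r)^\alpha r^{2-Q}\log(r/s))$ in total. This proves \eqref{hold}.
\end{proof}

\subsection{Small scales}
Fix $\zeta_0\in\Sigma\setminus\mc C$, and put $R=c_1\ell(\zeta_0)$ and $B_0=B(\zeta_0,100R)$. We choose the constant $c_1$ so small that $B_0$ lies in a chart and $|\nb\rho|\approx\ell\approx R$ on $B_0$. A \emph{bump of radius $r$} is a smooth function $\phi$, supported in a ball of radius $r$ centered on $\Sigma$, with $|\nb^k\phi|\lesssim r^{-k}$ for $k\le2$.

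\begin{Lem}\label{lem:bump}
Let $\phi$ be a bump of radius $r\lesssim R$ supported in $B_0$, and put $w=\phi\rho/|\nb\rho|$. Then
\begin{equation}\label{rep}
\mc P\phi=\int_\Omega P(\cdot,\eta)Lw(\eta)\,dv(\eta)-1_\Omega w.
\end{equation}
We have $|\nb\mc P\phi|\lesssim1$ on $B_0\setminus\Sigma$, and $\nb\mc S\phi$ is bounded on $M\setminus\Sigma$. Moreover, $\nb\mc P\phi$ extends continuously to $\Sigma\setminus\mc C$ from each side, and \eqref{jumps} holds for $h=\phi$.
\end{Lem}

\begin{proof}
On $\Sigma$ we have $w=0$ and $\nabla_\nu w=\phi$. Green's formula gives
\[
\int_\Omega(\langle\nb w,\nb g\rangle+Vwg)\,dv=\int_\Omega g\,Lw\,dv-\oint_\Sigma g\phi\,d\sigma.
\]
Take for $g$ the potential, with kernel $G$ or $N$, of an arbitrary test function. This proves \eqref{rep} on $M$ for $P=G$, and on $\overline\Omega$ for $P=\Pi$. Integrating the latter identity against $\omega^\xi$ proves it on $\Omega_-$.

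On the support of $\phi$, the function $\rho/|\nb\rho|$ is $O(r)$, and its first and second horizontal derivatives are $O(1)$ and $O(1/R)$. So $|\nb w|\lesssim1$ and $|Lw|\lesssim1/r$. The integral of $d(\xi,\cdot)^{1-Q}$ over any ball of radius $r$ is $O(r)$. Hence \eqref{size} gives the stated bounds, and also the continuity, by uniform integrability.

For $P=G$, the gradient of the integral in \eqref{rep} is continuous across $\Sigma$. For $P=\Pi$, that integral has zero Neumann data and is smooth up to $\Sigma\setminus\mc C$ by Lemma~\ref{lem:KN}. In both cases \eqref{jumps} follows.
\end{proof}

\begin{Lem}\label{lem:loc}
If $1<p<\infty$ and $h$ is supported in $\Sigma(\zeta_0,5R)$, then
\[
\|(\nb\mc Ph)^*\|_{L^p(\Sigma(\zeta_0,R))}\lesssim\|h\|_{L^p},
\]
uniformly in $\zeta_0$.
\end{Lem}

\begin{proof}
We use the following theorem of Christ \cite[Theorem 10]{Ch}. Let $T$ be an integral operator on a space of homogeneous type, whose kernel is bounded and satisfies the standard size and H\"older estimates. Suppose each ball $B$ supports a function $b_B$ with $|\int b_B|\ge\sigma(B)/C$ and
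\[
\|b_B\|_\infty+\|Tb_B\|_\infty+\|T^tb_B\|_\infty\le C.
\]
Then $\|T\|_{L^2\to L^2}$ is bounded in terms of $C$, the standard estimates and the space alone.

Fix a side $\Omega_\pm$ and an index $j$. Let $\psi$ be a bump supported in $B(\zeta_0,20R)$ and equal to one on $B(\zeta_0,10R)$. Let $\chi_\eps(\zeta,\eta)=\chi(\|\zeta^{-1}\eta\|/\eps)$, where $\chi$ is smooth, one on $[0,1]$ and zero on $[2,\infty)$. Let $T_\eps$ be the operator on $\Sigma$ with kernel
\[
\psi(\zeta)\psi(\eta)(1-\chi_\eps(\zeta,\eta))X_jP(\zeta,\eta).
\]
By Lemma~\ref{lem:ker}, these kernels satisfy the standard estimates uniformly in $\eps$. We test them on a nonnegative bump $b$ adapted to a given ball.

First, $T_\eps b(\zeta)=\psi(\zeta)X_j\mc P\phi(\zeta)$, where $\phi=\psi b-\psi b\chi_\eps(\zeta,\cdot)$. A product of bumps is a bump with the smallest of their radii. So $\phi$ is a difference of two bumps, and $|T_\eps b|\lesssim1$ by Lemma~\ref{lem:bump}.

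Next, $T_\eps^tb(\eta)=\psi(\eta)\oint\phi\,X_jP(\cdot,\eta)\,d\sigma$. Here $\phi$ vanishes near $\eta$, and is again a difference of two bumps, supported in balls $B_i$ of radii $r_i\lesssim R$. On $B_0$, write $X_j=a\nu+Z$ with $a=\langle X_j,\nu\rangle$, so that $Z\rho=0$. Both $\nb a$ and the divergence of $Z$ with respect to $\sigma$, which equals $\Div Z+Z\log|\nb\rho|$, are $O(1/R)$. Integration by parts on $\Sigma$ gives
\[
\Big|\oint\phi\,ZP(\cdot,\eta)\,d\sigma\Big|\lesssim\sum_i\frac1{r_i}\oint_{\Sigma\cap B_i}d(\cdot,\eta)^{2-Q}d\sigma\lesssim1.
\]
Since $LP(\cdot,\eta)=0$ in $\Omega_\pm$, Green's formula gives
\[
\Big|\oint a\phi\,\nabla_\nu P(\cdot,\eta)\,d\sigma\Big|=\Big|\int_{\Omega_\pm}\big(\langle\nb(a\phi),\nb P\rangle+Va\phi P\big)dv\Big|\lesssim\sum_i\frac1{r_i}\int_{B_i}d(\cdot,\eta)^{1-Q}dv\lesssim1.
\]
So $|T_\eps^tb|\lesssim1$, and the $T_\eps$ are uniformly bounded on $L^2$. By Calder\'on--Zygmund theory \cite[Chapter I]{St}, the operator $T_*h=\sup_\eps|T_\eps h|$ is bounded on $L^p$.

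Finally, let $\zeta\in\Sigma(\zeta_0,R)$ and $\xi\in\Gamma_\pm(\zeta)$. If $\delta(\xi)\ge R$, then $d(\xi,\eta)\approx\delta(\xi)\lesssim\ell(\xi)$ on the support of $h$, and \eqref{size} gives $|\nb\mc Ph(\xi)|\lesssim\mc Mh(\zeta)$. Otherwise let $\eps$ be a large multiple of $\delta(\xi)$, and write
\[
X_j\mc Ph(\xi)-T_\eps h(\zeta)=\oint\Big\{\chi_\eps(\zeta,\eta)X_jP(\xi,\eta)+(1-\chi_\eps(\zeta,\eta))\big(X_jP(\xi,\eta)-X_jP(\zeta,\eta)\big)\Big\}h(\eta)\,d\sigma(\eta).
\]
This is $O(\mc Mh(\zeta))$ by \eqref{size} and \eqref{smooth}. The lemma follows.
\end{proof}

\subsection{Large scales}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
Cover $\Sigma$ by finitely many open sets $O$, each with a pair $(\beta,\kappa)$, such that \eqref{sub} holds, and \eqref{size} holds for $\xi\in\Gamma_\pm(\zeta)$ whenever $\zeta\in O$. For $P=G$ take $(0,n+1)$. For $P=\Pi$, Lemma~\ref{lem:geom} and Proposition~\ref{prop:grad} allow
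\[
(\beta,\kappa)=\begin{cases}(\beta_0,n+1)&\text{if }n\ge2,\\ (\frac35,2)&\text{if $n=1$, near a degenerate point},\\ (\beta_0,3)&\text{if $n=1$, near any other point}.\end{cases}
\]
In the second case, note that any $\xi\in\Gamma_\pm(\zeta)$ far from the degenerate point has $\ell(\xi)\gtrsim\delta(\xi)\gtrsim1$. In all three cases $\kappa/\beta>p_n$. When $\mc C\ne\emptyset$, we let $p_*$ be the least of these ratios.

Since $\ell$ is Lipschitz, we can cover $\Sigma\setminus\mc C$ by balls $\Sigma(\zeta_i,R_i)$, with $R_i=c_1\ell(\zeta_i)$, such that the balls $\Sigma(\zeta_i,5R_i)$ have bounded overlap. On $\Sigma(\zeta_i,R_i)$, split $h=h_i+h_i'$, where $h_i=h1_{\Sigma(\zeta_i,5R_i)}$. By Lemma~\ref{lem:loc}, the total contribution of the $h_i$ to $\|(\nb\mc Ph)^*\|_{L^p}^p$ is $O(\|h\|_{L^p}^p)$.

Let $\zeta\in O\cap\Sigma(\zeta_i,R_i)$ and $\xi\in\Gamma_\pm(\zeta)$. For $\eta$ in the support of $h_i'$ we have $d(\xi,\eta)\gtrsim d(\zeta,\eta)\gtrsim\ell(\zeta)$. Also $\ell(\xi)\gtrsim\ell(\zeta)$. So \eqref{size} gives $|\nb P(\xi,\eta)|\lesssim d(\zeta,\eta)^{1-Q+\beta}\ell(\zeta)^{-\beta}$, and therefore
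\[
(\nb\mc Ph_i')^*(\zeta)\lesssim\sum_{k\ge0}2^{k\beta}H_k(\zeta),\qquad H_k(\zeta):=\avg_{\Sigma(\zeta,2^k\ell(\zeta))}|h|.
\]
Here we set $H_k(\zeta)=0$ when $2^k\ell(\zeta)$ exceeds a fixed large constant. We claim that
\begin{equation}\label{hardy}
\|H_k\|_{L^p(O)}^p\lesssim2^{-k\kappa}\|\mc Mh\|_{L^p}^p.
\end{equation}

For each dyadic $r$, cover $\Sigma$ with bounded overlap by surface balls $S$ of radius $r$. Keep only those $S$ for which the set
\[
S'=\{\zeta\in O\cap S:r/2<2^k\ell(\zeta)\le r\}
\]
is nonempty. Then $\sigma(S')\lesssim2^{-k\kappa}\sigma(S)$ by \eqref{sub}, and $H_k\lesssim\inf_S\mc Mh$ on $S'$. By \eqref{sub} again, the set $S''=S\cap\{\ell\ge c'r\}$ has at least half the measure of $S$ if $c'$ is small. Hence
\[
\oint_{S'}H_k^p\,d\sigma\lesssim2^{-k\kappa}\oint_{S''}(\mc Mh)^p\,d\sigma.
\]
Since $S'\neq\emptyset$, we have $\ell\approx r$ on $S''$. So the sets $S''$ have bounded overlap as $S$ and $r$ both vary, and summing proves \eqref{hardy}.

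The series $\sum2^{k(\beta-\kappa/p)}$ converges when $p\beta<\kappa$. If $\mc C=\emptyset$, only finitely many $H_k$ are nonzero. This proves the maximal estimates.

Every $h\in C_c^\infty(\Sigma\setminus\mc C)$ is a linear combination of bumps as in Lemma~\ref{lem:bump}. For such $h$ the limits exist and \eqref{jumps} holds. These functions are dense in $L^p(\Sigma)$, so the maximal estimates extend both facts to all $h$.
\end{proof}

\section{The solution to the Neumann problem}\label{s5}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:nonchar}. Fix $1<p<p_*$.

\subsection{Uniqueness}
Let $u$ solve \eqref{N} with $h=0$. By \eqref{car}, $|\nb u|\delta^{-\beta_0}\in L^1(\Omega)$. Let $u_k=\max\{-k,\min\{u,k\}\}$. Applying \eqref{poi} to $u_k$ and letting $k\to\infty$ shows that $u\in L^1(\Omega)$.

Given $F\in C_c^\infty(\Omega)$, put $g=\int_\Omega N(\cdot,\eta)F(\eta)\,dv$. This function is bounded, and it is smooth up to $\Sigma\setminus\mc C$ with $\nabla_\nu g=0$. By \eqref{size}, $|\nb g|\lesssim\ell^{-\beta_0}\lesssim\delta^{-\beta_0}$. Hence $(\nb g)^*\lesssim\ell^{-\beta_0}$, which is in $L^1(\Sigma)$ by \eqref{sub}. So Lemma~\ref{lem:div} applies to $W=g\nb u-u_k\nb g$, with $q=0$, and gives
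\[
\int_\Omega\big(\langle\nb g,\nb(u-u_k)\rangle+Vg(u-u_k)+u_kF\big)\,dv=0.
\]
By dominated convergence, $\int_\Omega uF\,dv=0$. Thus $u=0$.

\subsection{Existence}
Put
\[
A=-\tfrac12I+\mc N=\nabla_\nu^+\mc S,\qquad J=(\nabla_\nu^+-\nabla_\nu^-)\mc U.
\]
Both operators are bounded on $L^p(\Sigma)$ by Proposition~\ref{prop:max}. It suffices to check that they are inverse to each other on $C_c^\infty(\Sigma\setminus\mc C)$. We use the fact that $\mc Sh$ and $\mc Uh$ are continuous on $M$ when $h$ is bounded. This follows from \eqref{ahl} and \eqref{size}.

Let $h\in C_c^\infty(\Sigma\setminus\mc C)$ and $U=-\mc Uh$. For $\phi\in C^\infty(M)$, apply Lemma~\ref{lem:div} to $\phi\nb U-U\nb\phi$ on both sides of $\Sigma$, and add the results:
\[
\int_MU\,L\phi\,dv=\oint_\Sigma\phi\,(\nabla_\nu^-U-\nabla_\nu^+U)\,d\sigma=\oint_\Sigma\phi\,Jh\,d\sigma.
\]
Therefore $U=\mc SJh$, and $AJh=\nabla_\nu^+U=h$.

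Conversely, let $f\in C_c^\infty(\Sigma\setminus\mc C)$. Then $h=Af$ is bounded by Lemma~\ref{lem:bump}. The functions $\mc Sf$ and $-\mc Uh$ both solve \eqref{N}, so they agree on $\overline\Omega$. By the maximum principle they also agree on $\Omega_-$. Hence $JAf=(\nabla_\nu^--\nabla_\nu^+)\mc Sf=f$.

So $A$ is invertible on $L^p(\Sigma)$, with inverse $J$. For any $h\in L^p(\Sigma)$, the function $u=\mc SJh=-\mc Uh$ solves \eqref{N}, and Proposition~\ref{prop:max} gives the estimate for $(\nb u)^*$.

\subsection{Regularity}
Suppose $p\ge2$. Then $\nb u\in L^2(\Omega)$ by \eqref{car}, and $u\in L^2(\Omega)$ by \eqref{size} and Schur's test. Lemma~\ref{lem:div}, applied to $\phi\nb u$, gives the weak formulation
\[
\int_\Omega(\langle\nb u,\nb\phi\rangle+Vu\phi)\,dv+\oint_\Sigma h\phi\,d\sigma=0\qquad\text{for all }\phi\in C^\infty(\overline\Omega).
\]
This completes the proof of Theorem~\ref{thm:main}.

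If $\mc C=\emptyset$, then $p_*=\infty$. If in addition $h$ is smooth, then it is a linear combination of bumps. By \eqref{rep} and the Neumann case of Lemma~\ref{lem:KN}, $\mc Uh$ is smooth on $\overline\Omega$. By the Dirichlet case, it is then smooth on $\overline\Omega_-$. Hence $f=Jh$ is smooth, and Theorem~\ref{thm:nonchar} follows.\qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{s6}

We use a dumbbell construction. Let $x_*=y_1$ if $n=1$, and $x_*=x_2$ if $n\ge2$. For large $m$, consider the dilation-invariant domain
\[
C_m=\{t+m^2x_1^2-mx_*^2>0\}\subset\He^n.
\]
It is close to two half-spaces joined by a thin neck. We will find a solution with zero Neumann data that decays very slowly at the origin.

\subsection{The model}
When $n\ge2$, in this subsection we consider only functions independent of $y$, and we integrate only in $(x,t)$. Let $K_r$ be the box on which $|t|<r^2$ and all the other coordinates in use are less than $r$ in absolute value. A function is \emph{odd} if it changes sign under the automorphism $(x,y,t)\mapsto(-x,-y,t)$, which preserves $C_m$. An example is $\varsigma=\sgn x_1$. We will use three properties of $C_m$:
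\begin{enumerate}[(i)]
\item $C_m$ contains $K_1\cap\{|x_1|>2m^{-1/2}\}$;
\item $|x_*|\le m^{-1/2}$ on $\overline{C_m}\cap K_1\cap\{x_1=0\}$;
\item moving along $X_1=\partial_{x_1}$ away from $\{x_1=0\}$ never leaves $C_m$.
\end{enumerate}
Let $\chi_\eps$ be the logarithmic cutoff in the variable $|(x_1,x_*)|$ that vanishes below $\eps^2$ and equals one above $\eps$. Then $\int_{K_1}|\nb\chi_\eps|^2\to0$ as $\eps\to0$. By (ii), $\varsigma\chi_\eps$ is locally Lipschitz on $\overline{C_m}\cap K_1$ once $m>\eps^{-4}$.

For a function $u$ on $C_m\cap K_1$, put
\[
a(r)=\avg_{C_m\cap K_r}\varsigma u,\qquad e(r)=\Big(\avg_{C_m\cap K_r}|u-a(r)\varsigma|^2\Big)^{1/2}.
\]

\begin{Lem}\label{lem:slow}
There is an $\eps_0>0$ such that the following holds for each small $\tau>0$ and all $m\ge m(\tau)$. Let $u\in S^{1,2}(C_m\cap K_1)$ be an odd solution of $\Delta_0u=0$ with zero Neumann data. If $a(1)>0$ and $e(1)\le\eps_0a(1)$, then
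\[
a(\tau)\ge a(1)/2\qquad\text{and}\qquad e(\tau)\le\eps_0a(\tau).
\]
Moreover, a solution satisfying these hypotheses exists.
\end{Lem}

\begin{proof}
Suppose there are counterexamples $u_m$ with $a(1)=1$, along a sequence $m\to\infty$. By Caccioppoli's inequality, their energies in $C_m\cap K_{3/4}$ are bounded. By (i), a subsequence converges locally smoothly in $K_1\cap\{x_1\ne0\}$ to an odd function $u$. By (iii) and the one-dimensional Sobolev inequality,
\[
\int_{C_m\cap K_{1/2}\cap\{|x_1|<s\}}u_m^2\lesssim s
\]
uniformly in $m$. Hence $1_{C_m}u_m\to u$ in $L^2(K_{1/2})$.

Test the equation with $\phi\chi_\eps1_{\{x_1>0\}}$, where $\phi\in C_c^\infty(K_{3/4})$. Let $m\to\infty$, and then $\eps\to0$. This shows that $u$ has zero Neumann data on the half-space $\{x_1>0\}$, whose boundary is noncharacteristic. Let $u(0^+)$ be its value at the origin from this side. Lemma~\ref{lem:KN}, applied to $u-1$, gives a constant $C_0\ge2$, depending only on $n$, such that
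\[
|u(0^+)-1|\le C_0\eps_0,\qquad|u-u(0^+)|\le C_0\eps_0\tau\quad\text{on }K_\tau\cap\{x_1>0\},
\]
for $\tau\le1/C_0$. Take $\eps_0=1/(8C_0)$ and $\tau<1/(2C_0)$. Since $u$ is odd, in the limit we have $a(\tau)\ge\frac34$ and $e(\tau)\le\eps_0/2$. This is a contradiction.

For existence, minimize the energy on $C_m\cap K_1$ among the functions $\varsigma\chi_\eps+\phi$. Here $\phi$ ranges over the closure in $S^{1,2}$ of the functions that vanish near $\partial K_1$. By (iii), $\|\phi\|_{L^2}\le\|X_1\phi\|_{L^2}$. So the minimizer $u$ exists and is unique, and hence it is odd. It satisfies $\|\phi\|_{L^2}\le2\|\nb\chi_\eps\|_{L^2}$. Thus $u$ is as close to $\varsigma$ in $L^2$ as we wish, provided $\eps$ is small and $m$ is large.
\end{proof}

Given $p>p_n$, choose $\tau$ so small that
\[
\gamma:=\frac{\log2}{\log(1/\tau)}<1-\frac{p_n}p.
\]
Fix $m\ge m(\tau)$, and let $u_0$ be the solution given by Lemma~\ref{lem:slow}. Applying the lemma repeatedly to dilates of $u_0$, we get $a(r)\gtrsim r^\gamma$ for $r=\tau^j$. Since $u_0$ is odd, $a(r)\le\avg_{C_m\cap K_r}|u_0-c|$ for every constant $c$. So \eqref{poi} gives
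\begin{equation}\label{low}
\avg_{C_m\cap B(\zeta,Cr)}|\nb u_0|\gtrsim r^{\gamma-1},\qquad r=\tau^j,
\end{equation}
for $\zeta=0$ and large $j$. If $n\ge2$, then by left translation \eqref{low} holds for every $\zeta=(0,y,0)$. On the other hand, near the origin $u_0$ is bounded, and $|\nb u_0|\lesssim\ell^{-\beta}$ for some $\beta<1$ by Proposition~\ref{prop:grad}.

\subsection{Transfer to the sphere}
The Cayley transform identifies $\He^n$ with the complement of a point in $\mathbb S^{2n+1}$. There is a smooth positive function $\Lambda$ such that $L(w/\Lambda)$ is a smooth positive multiple of $\Delta_0w$ \cite{JL}. On bounded sets the two horizontal metrics are conformal and comparable.

Let $\Omega\subset\He^n$ be a bounded smooth domain that coincides with $C_m$ near the origin. Let $\psi$ be a cutoff with small support that equals one near the origin. Put
\[
F=L(\psi u_0/\Lambda)\quad\text{in }\Omega,\qquad w=\int_\Omega G(\cdot,\eta)F(\eta)\,dv(\eta),\qquad u=\psi u_0/\Lambda-w.
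\]
Since $\Delta_0u_0=0$, we have $|F|\lesssim\ell^{-\beta}\lesssim\delta^{-\beta}$. By \eqref{car}, $\int_{B(\xi,s)}\delta^{-\beta}dv\lesssim s^{Q-\beta}$ for every ball. As $\beta<1$, it follows that $\nb w$ is continuous on the sphere.

Thus $Lu=0$ in $\Omega$, and $(\nb u)^*\lesssim\ell^{-\beta}\in L^1(\Sigma)$. On $\Sigma\setminus\mc C$,
\[
h:=\nabla_\nu u=u_0\nabla_\nu(\psi/\Lambda)-\nabla_\nu w,
\]
which is bounded. By uniqueness, $u$ is the solution of \eqref{N} with data $h$.

Near the origin, $|\nb u|\ge c|\nb u_0|-C$. So \eqref{low}, \eqref{car} and H\"older's inequality give
\[
\oint_{\Sigma(\zeta,C'r)}\big((\nb u)^*\big)^p\,d\sigma\gtrsim r^{2n+1-p(1-\gamma)}
\]
for $r=\tau^j$ with $j$ large. If $n=1$, we use this with $\zeta=0$. If $n\ge2$, we sum over about $r^{-n}$ disjoint balls centered at points $(0,y,0)$ near the origin. In both cases
\[
\|(\nb u)^*\|_{L^p(\Sigma)}^p\gtrsim r^{p_n-p(1-\gamma)},
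\]
and the right side tends to infinity with $j$. Hence $(\nb u)^*\notin L^p(\Sigma)$.

Finally, if $h=(-\frac12I+\mc N)f$ for some $f\in L^p(\Sigma)$, then $u=\mc Sf$ by uniqueness. This would contradict Proposition~\ref{prop:max}.\qed

\end{document}
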